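# The quantitative energy problem for Markov decision processes is undecidable, even for a gambler with two bets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is undecidable whether a controller can keep the energy level of a finite Markov decision process (MDP) nonnegative with probability at least a given rational. This holds already for a gambler who repeatedly chooses between two bets with bounded integer payoffs and wants to avoid ruin. We also settle the quantitative termination problem for one-counter MDPs, open since 2010, and the threshold problems for expected termination time, partial and conditional expectations, and conditional value-at-risk. All are undecidable. Finally, termination of a single-path linear-constraint loop from a given initial state is undecidable over ℤ, ℚ and ℝ.

## 1. Introduction

In an *energy MDP*, transitions carry integer weights, and the initial credit plus the accumulated weight must never become negative. With weights in {−1, 0, 1} this is a *one-counter MDP*, and violating the condition is called *termination*.

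Chatterjee and Doyen [8] studied whether the energy condition, together with a parity condition, can be met with probability 1. Mayr, Schewe, Totzke and Wojtczak [13] later corrected that analysis and re-established its NP ∩ coNP bound. The underlying quantitative question is whether the condition can be met with probability at least $p$. It has remained open even without a parity condition.

### Previous results

- Brázdil, Brožek, Etessami, Kučera and Wojtczak [5] showed that almost-sure termination of one-counter MDPs is decidable in polynomial time. They asked whether the optimal termination probability can be compared with a given rational.
- Brázdil, Brožek, Etessami and Kučera [6] showed that the maximal and minimal termination probabilities can be approximated to any precision, and again left the comparison problem open. Approximation is also possible for expected termination times [7] and energy-parity objectives [9].
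- Piribauer and Baier [15] obtained the strongest evidence against decidability. They reduced the Positivity problem for linear recurrence sequences, whose decidability is unknown, to this and several related threshold problems. They remarked that they knew no natural undecidable problem for finite MDPs with one weight function and one objective.
- The one-state case is the *solvency game* of Berger, Kapur, Schulman and Vazirani [4], who showed that optimal play need not be eventually constant in the gambler's wealth. Guilmant, Luca, Mayr, Ouaknine and Worrell [11] recently showed that it can be aperiodic.

### New results

A *bet* is a finitely supported rational probability distribution on ℤ. In a solvency game the gambler repeatedly chooses a bet, and its outcome is added to her credit. She is *ruined* if the credit becomes negative. Strategies may use history and randomization. Write $\mathrm{val}(A,B)$ for the supremum probability of never being ruined, starting from credit 0, when the bets are $A$ and $B$.

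**Theorem 1.** There is an integer $N$ with the following property. Let $A$ be the fixed bet
$$\Pr(+1)=\frac12,\qquad \Pr(0)=\frac{N}{2(N+1)},\qquad \Pr(-i)=\frac1{2N(N+1)}\quad(1\le i\le N).$$
The input is a bet $B$ supported in $\{-2N,\dots,1\}$ and a rational $p$.

1. Deciding $\mathrm{val}(A,B)>p$ is $\Sigma^0_1$-complete. Deciding $\mathrm{val}(A,B)\ge p$, or $\mathrm{val}(A,B)=p$, is $\Pi^0_1$-complete. Hardness holds on instances whose value is rational and attained.
2. It is undecidable whether some optimal strategy is an eventually constant function of the credit. The same holds for "ultimately periodic".

Two bets is the minimum. With one bet the process is a recursive Markov chain, for which the threshold problem is decidable [10].

A solvency game is an energy MDP with a single controlled state, and subdividing its transitions makes all weights $-1$, $0$ or $1$. So the quantitative energy and energy-parity problems are undecidable for MDPs of bounded size, in which only the probabilities are unbounded input data.

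**Theorem 2.** For each of the following quantities in finite MDPs with one integer weight function, both "value $>p$" and "value $\ge p$" are undecidable:

1. the maximal, and the minimal, termination probability of a one-counter MDP;
2. the maximal, and the minimal, probability of reaching a goal with nonnegative accumulated weight (the cost problem);
3. the maximal, and the minimal, expected termination time of a one-counter MDP that terminates almost surely under every strategy;
4. the maximal partial expectation and the maximal conditional expectation of the weight accumulated before a goal;
5. the maximal conditional value-at-risk of that weight.

This covers all the single-weight threshold problems in the main result of [15].

A *linear-constraint loop* is a transition relation given by one conjunction of non-strict rational linear inequalities in the old and new values of its variables; see the survey [3]. For integer loops, Ben-Amram, Genaim and Masud [2] proved EXPSPACE-hardness of termination under initial conditions, and undecidability if an irrational coefficient is allowed. Karimov, Ouaknine and Worrell [12] recently proved that termination from *all* states is decidable over ℝ. Fixing the initial state changes the answer.

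**Theorem 3.** It is undecidable whether a linear-constraint loop has an infinite run from a given initial state. This holds over each of ℤ, ℚ and ℝ, with a fixed number of variables.

### The idea

It is known that Bellman equations can carry out signed arithmetic as a small perturbation of a positive background [1, 15], and that piecewise-linear networks can simulate machines [16]. This is not enough for a threshold problem. The value of the MDP is a discounted sum of everything the simulation does. If the machine runs forever, this sum is in general an unknown real number, so there is no rational to compare it with.

Our main idea is a simulation whose discounted total is known in advance unless the machine halts. Every operation except the zero test is balanced locally. Each zero test is *paid for in advance*: while the machine builds up a counter, it also computes the discounted contribution of the test that will eventually empty that counter, and subtracts it. The total then telescopes (Section 3). We compress this simulation into one scalar recurrence with a single maximum (Section 4), and realize that recurrence with two bets (Section 5).

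### Notation

We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$, applied coordinatewise to vectors and sequences. The $\ell_1$ norm is $\|\cdot\|$, and $[\,\cdot\,]$ is the indicator of a condition.

A sequence $(g_n)_{n\ge0}$ is extended by zero to negative indices and identified with the series $g(z)=\sum g_nz^n$. Products are convolutions: $(ag)_n=\sum_j a_jg_{n-j}$. The *tail sums* of a polynomial $a$ are the numbers $\sum_{j\ge i}a_j$.

## 2. Machines that work in rounds

A *round machine* has a finite state set $Q$, an initial state $q_0$, a distinguished state $q_{\rm halt}$, and maps
$$\delta:Q\times\{0,1\}\to Q,\qquad e:Q\times\{0,1\}\to\mathbb N.$$

Time $t=0,1,\dots$ is divided into consecutive rounds of lengths $c_0,c_1,\dots$. Let $b_t=1$ if $t$ is the last step of a round, and $b_t=0$ otherwise. At step $t$ the machine emits $e_t=e(q_t,b_t)$ tokens and moves to $q_{t+1}=\delta(q_t,b_t)$. On input $m\in\mathbb N$, the round lengths are
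$$c_0=2+2^m,\qquad c_{i+1}=2+(\text{number of tokens emitted in round } i).$$
The run is defined for all $t$. We say the machine *halts* if $q_t=q_{\rm halt}$ for some $t$.

**Lemma 4.** There is a round machine whose set of halting inputs is $\Sigma^0_1$-complete and whose round lengths are unbounded on every non-halting input.

*Proof.* By Minsky [14], there is a two-counter machine for which halting from counter values $(m,0)$ is $\Sigma^0_1$-complete. We use his prime-power encoding.

The round machine idles for the first two steps of each round; call the other steps *useful*. Counter values $(\alpha,\beta)$ after $j$ instructions are represented by a round with $2^\alpha3^\beta5^j$ useful steps.

Each instruction takes two rounds. In the first, the machine emits five tokens per useful step and counts the useful steps modulo 6. This tells it which counters are zero. In the second, it updates the counters. It multiplies by 1, 2 or 3 by emitting that many tokens per useful step. It divides by 2 or 3 by emitting one token at every second or third useful step. The factor $5^j$ makes the round lengths unbounded. ∎

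Fix this machine. For an input $m$, let $\chi=1$ if it halts and $\chi=0$ otherwise. Our constructions also take a sign $\sigma\in\{-1,+1\}$. They produce a value and a computable rational threshold such that
$$\operatorname{sign}(\text{value}-\text{threshold})=\sigma\chi. \tag{1}$$
With $\sigma=+1$, the comparison "$>$" holds exactly when the machine halts. With $\sigma=-1$, the comparisons "$\ge$" and "$=$" hold exactly when it does not.

## 3. A simulation with a known discounted total

**Lemma 5.** There are integer constants $d,K\ge1$ with the following property. Given $m$, $\sigma$ and a rational $\lambda\in(0,1/10]$, one can compute $H\in\mathbb Q^{d\times d}$, $x_0\in\mathbb Q^d$ and a rational $\theta\in[0,30]$ such that the orbit $x_{t+1}=(Hx_t)^+$ satisfies:

- **(i)** $H$ has zero diagonal, and $6\sum_{i,j}|H_{ij}|\le K$.
- **(ii)** $x_t\in[0,6]^d$. Unless $x_t=0$, its first three coordinates equal 1.
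- **(iii)** $\sum_t\lambda^t\|x_t\|$ is a rational in $[0,30]$, and $\operatorname{sign}\big(\sum_t\lambda^t\|x_t\|-\theta\big)=\sigma\chi$.
- **(iv)** If $\chi=1$, then $x_t=0$ for all large $t$. If $\chi=0$, then some fixed coordinate of $Hx_t$ is positive for infinitely many $t$ and negative on arbitrarily long intervals of $t$.

*Proof.*

**Registers.** At time $t$, suppose that $n$ steps of the current round remain after step $t$, and that $E$ tokens were emitted in this round before step $t$. Define four registers with values in $[0,1]$:
$$o_t=1,\qquad u_t=2^{-n},\qquad w_t=2^{-E},\qquad v_t=\lambda^{E}.$$
They evolve by
$$(o,u,w,v)_{t+1}=\begin{cases}(o_t,\ 2u_t,\ 2^{-e_t}w_t,\ \lambda^{e_t}v_t)&\text{if } b_t=0,\\ (o_t,\ 2^{-e_t-1}w_t,\ o_t,\ o_t)&\text{if } b_t=1.\end{cases} \tag{2}$$

Every round has at least two steps. Checking the cases $u_t=1$, $u_t=1/2$ and $u_t\le1/4$ therefore gives
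$$b_{t+1}=(4u_t-1-3b_t)^+. \tag{3}$$

Define the *prepayment* $\pi_t=b_t\lambda^{e_t}v_t$, with $\pi_{-1}=0$. It equals $\lambda^{c_{i+1}-2}$ at the last step of round $i$, and is zero at all other steps.

**The state vector.** Let $\bar x_t$ have the following coordinates:

- the constant $1$;
- the look-ahead bit $b_{t+1}$;
- $X_t[q,b,r]=[q_t=q]\,[b_t=b]\,r_t$, for $q\in Q$, $b\in\{0,1\}$ and $r\in\{o,u,w,v\}$;
- $y_t=6-(o_t+u_t+w_t+v_t)-\pi_{t-1}+\sigma[q_t=q_{\rm halt}]$.

All coordinates lie in $[0,6]$, and $\bar x_0$ is computable.

Call a quantity *linear* if it is a linear form in $\bar x_t$ whose coefficients are rational polynomials in $\lambda$, independent of $t$ and $m$. Any linear combination of the registers at time $t$, with such coefficients chosen according to $(q_t,b_t)$, is linear. By (2), the four registers at time $t+1$ are thus linear. So are $\pi_t$, $[q_t=q]$ and $[q_{t+1}=q]$. The quantities $1$, $b_{t+1}$ and $[b_{t+1}=b]$ are linear as well.

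Each coordinate of $\bar x_{t+1}$ is the positive part of a linear quantity. The constant and $y_{t+1}$ are themselves linear and nonnegative. For the others,
$$b_{t+2}=(4u_{t+1}-1-3b_{t+1})^+,$$
$$X_{t+1}[q,b,r]=\big(r_{t+1}+[q_{t+1}=q]+[b_{t+1}=b]-2\big)^+.$$
Hence $\bar x_{t+1}=(\bar H\bar x_t)^+$ for a matrix $\bar H$ whose entries are bounded uniformly in $\lambda$.

Subtract the linear form $6[q_t=q_{\rm halt}]$ from every row of $\bar H$, obtaining $H'$. Let $x'_0=\bar x_0$ and $x'_{t+1}=(H'x'_t)^+$. If $T\le\infty$ is the first halting time, then $x'_t=\bar x_t$ for $t\le T$, and $x'_t=0$ for $t>T$.

**The total.** The $X$-coordinates sum to $o_t+u_t+w_t+v_t$. Therefore
$$\|\bar x_t\|=\mu_t+\sigma[q_t=q_{\rm halt}],\qquad\text{where }\ \mu_t=7+b_{t+1}-\pi_{t-1}\in[6,8].$$
Let $\tau_i$ be the last step of round $i$, so that $\tau_0=c_0-1$ and $\tau_{i+1}=\tau_i+c_{i+1}$. Then
$$\sum_{t\ge0}\lambda^tb_{t+1}=\sum_{i\ge0}\lambda^{\tau_i-1},\qquad
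\sum_{t\ge0}\lambda^t\pi_{t-1}=\sum_{i\ge0}\lambda^{\tau_i+1}\lambda^{c_{i+1}-2}=\sum_{i\ge0}\lambda^{\tau_{i+1}-1}.$$
The two series cancel except for one term. Whatever the machine does,
$$\sum_{t\ge0}\lambda^t\mu_t=\frac7{1-\lambda}+\lambda^{c_0-2}=:\theta'. \tag{4}$$

If $T=\infty$, then $\sum_t\lambda^t\|x'_t\|=\theta'$. If $T<\infty$, the sum has finitely many nonzero terms, so it is rational, and
$$\sum_t\lambda^t\|x'_t\|-\theta'=\sigma\lambda^T-\sum_{t>T}\lambda^t\mu_t .$$
The last sum is at most $8\lambda^{T+1}/(1-\lambda)<\lambda^T$, so the difference has sign $\sigma$. Both $\theta'$ and the total are at most $9/(1-\lambda)\le10$.

**Three copies.** Put $x_t=(x'_t,x'_t,x'_t)$ and $\theta=3\theta'$. Let $H$ update each copy by applying $H'$ to the cyclically next copy. Then $H$ has zero diagonal. Order the coordinates so that the three constant coordinates come first. This gives (i)–(iii), and (iv) when $\chi=1$.

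When $\chi=0$, the look-ahead coordinate of $Hx_t$ is $4u_{t+1}-1-3b_{t+1}$. It is positive when $u_{t+1}=1/2$, which happens in every round. It is negative when $u_{t+1}\le1/8$, which holds at all but the last three steps of each round. Round lengths are unbounded, so (iv) follows. ∎

## 4. One recurrence with one maximum

**Proposition 6.** There is a constant $J\ge1$ with the following property. Given $m$, $\sigma$ and a rational $\varepsilon>0$, one can compute rational polynomials
$$\ell=\sum_{j=1}^J\ell_jz^j,\qquad f=\sum_{j=0}^{J-1}f_jz^j$$
and a rational $\theta\in[0,30]$ such that the sequence $k$ defined recursively by
$$k=(f+\ell k)^+ \tag{5}$$
satisfies:

- **(a)** $\|\ell\|\le\varepsilon$, $\ 0\le f_j\le6$, and $\ell_J+\sum_j\ell_j^+\le0$. In particular, all tail sums of $\ell$ are nonpositive.
- **(b)** $k(1)=\sum_nk_n$ is a rational in $[0,30]$, and $\operatorname{sign}(k(1)-\theta)=\sigma\chi$.
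- **(c)** If $\chi=1$, then $k$ has finite support. If $\chi=0$, then along some infinite arithmetic progression, $f+\ell k$ is positive infinitely often and negative for arbitrarily many consecutive terms.

*Proof.* Put $s_i=4^i$ for $1\le i\le d$, and let $S=\{s_1,\dots,s_d\}$ and $\Delta=S-S$. By uniqueness of base-4 expansions, a sum of at most three elements of $S$ determines the multiset of its summands. In particular, the differences $s_i-s_j$ with $i\ne j$ are distinct.

Let $L=4^d$, $M=6L$ and $J=M+2L$. Apply Lemma 5 with $\lambda=\min\{1/10,\ \varepsilon/(KJ)\}$. Define $f=\sum_ix_0(i)z^{s_i}$ and
$$\ell_{M+r}=\begin{cases}\lambda H_{ij}&\text{if } r=s_i-s_j,\\ -\lambda K&\text{if } |r|\le2L\text{ and } r\notin\Delta,\\ 0&\text{otherwise.}\end{cases}$$
This is consistent at $r=0$ because $H$ has zero diagonal. Since $2L\notin\Delta$, we have $\ell_J=-\lambda K$, and (a) follows.

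We claim that the solution of (5) is
$$k_{tM+s_i}=\lambda^tx_t(i)\quad(t\ge0,\ 1\le i\le d),\qquad k_n=0\ \text{ elsewhere}. \tag{6}$$
We check that this sequence satisfies (5). Call the positions $tM+S$ *block* $t$. Block $t$ contributes to $(\ell k)_n$ only in the window
$$n=(t+1)M+r,\qquad -2L\le r\le3L.$$
These windows are pairwise disjoint and disjoint from block 0. The window of block $t$ contains block $t+1$. Outside the windows, (5) reads $k_n=f_n$, which is true. Inside the window of block $t$, we have $f_n=0$ and
$$(\ell k)_n=\lambda^t\sum_j\ell_{M+r-s_j}\,x_t(j). \tag{7}$$
For $r=s_i$, this equals $\lambda^{t+1}(Hx_t)(i)$, as required.

It remains to show that (7) is nonpositive when $r\notin S$. This is clear if $x_t=0$, or if no $r-s_j$ lies in $\Delta$. Otherwise $r\in S+\Delta$, so $|r-s_j|\le2L$ for all $j$.

We show that at least one of $r-s_1$, $r-s_2$, $r-s_3$ lies outside $\Delta$. Suppose not, and write
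$$r=s_1+\alpha-\beta=s_2+\alpha'-\beta'\qquad(\alpha,\beta,\alpha',\beta'\in S).$$
Then $\{s_1,\alpha,\beta'\}=\{s_2,\alpha',\beta\}$ as multisets. Since $r\notin S$, we have $\beta\ne s_1$ and $\beta\ne\alpha$. Hence $\beta=\beta'$, and then $\alpha=s_2$. The same argument with $s_3$ in place of $s_2$ gives $\alpha=s_3$, a contradiction.

By Lemma 5(ii), one term of the sum in (7) therefore equals $-\lambda K$. The positive terms total at most $6\lambda\sum|H_{ij}|\le\lambda K$. This proves (6).

Part (b) now follows from Lemma 5(iii). Part (c) follows from Lemma 5(iv) and the case $r=s_i$ of (7). ∎

## 5. Two bets: proof of Theorem 1

Set
$$N=6J,\qquad \eta=\frac1{N(N+1)},\qquad \gamma=\frac{\eta}{18J},$$
and apply Proposition 6 with $\varepsilon=\gamma^2/2$.

### 5.1 Removing the input term

A solvency game has no way to supply the input $f$ directly. We first absorb $f$ into the coefficients of the recurrence.

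**Lemma 7.** One can compute a rational polynomial $a=\sum_{j=1}^Na_jz^j$, with $\|a\|\le\eta/2$ and nonpositive tail sums, such that the sequence
$$g_0=1,\qquad g_n=\min\{0,(ag)_n\}\quad(n\ge1) \tag{8}$$
is absolutely summable and satisfies $g(1)=1-\gamma(J+k(1))$.

If $\chi=1$, then $g$ has finite support. If $\chi=0$, then along some infinite arithmetic progression, $ag$ is negative infinitely often and positive for arbitrarily many consecutive terms.

*Proof.* Define $\tilde f$ and $\tilde k$ as follows.

| range | $\tilde f_n$ | $\tilde k_n$ |
|---|---|---|
| $0\le n<J$ | $\gamma\big(1-\sum_{j\le n}\ell_j\big)$ | $\gamma$ |
| $J\le n<2J$ | $0$ | $0$ |
| $n\ge2J$ | $\gamma f_{n-2J}$ | $\gamma k_{n-2J}$ |

Both sequences are nonnegative, and $\gamma/2\le\tilde f_n\le2\gamma$ for $0\le n<J$.

We have $\tilde k=(\tilde f+\ell\tilde k)^+$. In the first range this holds by the choice of $\tilde f$. In the second, $(\ell\tilde k)_n=\gamma\sum_{j>n-J}\ell_j\le0$. In the third, $(\tilde f+\ell\tilde k)_n=\gamma(f+\ell k)_{n-2J}$.

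Now put
$$a(z)=\ell(z^2)-z\tilde f(z^2),\qquad g(z)=1-z\tilde k(z^2).$$
Then $\deg a\le N$ and $\|a\|\le\varepsilon+8\gamma J\le9\gamma J=\eta/2$. The tail sums of $a$ are nonpositive, because those of $\ell$ are and $\tilde f\ge0$. Multiplying out gives
$$ag=\Big(\ell(z^2)+z^2(\tilde f\tilde k)(z^2)\Big)-z\,(\tilde f+\ell\tilde k)(z^2).$$

At odd indices, (8) is the equation for $\tilde k$. At an even index $2n\ge2$, we need $\ell_n+(\tilde f\tilde k)_{n-1}\ge0$. This is clear for $n>J$. For $n\le J$, it follows from
$$(\tilde f\tilde k)_{n-1}\ge\tilde f_{n-1}\tilde k_0\ge\gamma^2/2\ge|\ell_n|.$$
So $g$ satisfies (8). The remaining claims follow from these formulas and Proposition 6(b),(c). ∎

Since $\gamma(J+30)<2\eta<1/2$, we have $g(1)>1/2$.

### 5.2 The bets

Describe a bet with outcome $X\le1$ by the polynomial $G(z)=\mathbb E\,z^{1-X}$. For the bet $A$ of Theorem 1, we have $G_A=z+R_A/2$, where
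$$R_A=1-(1+N\eta)z+\eta\sum_{i=1}^Nz^{i+1}=(1-z)P,\qquad P=1-\eta\sum_{i=1}^N(z+\dots+z^i).$$
Note that $P(1)=1/2$ and $\|1-P\|=1/2$.

Define the bet $B$ by
$$R_B=(1-a)R_A,\qquad G_B=z+R_B/2=G_A-aR_A/2.$$
This is a probability distribution, for three reasons.

- $G_B(1)=1$, because $R_A(1)=0$.
- In degrees $0,\dots,N+1$, the coefficients of $G_A$ are at least $\eta/2$. The coefficients of $R_A$ have absolute value at most 2, so those of $aR_A/2$ have absolute value at most $\|a\|\le\eta/2$.
- In degree $n\ge N+2$, the coefficient of $G_B$ is $-\frac\eta2\sum_{j\ge n-N-1}a_j\ge0$.

Since $\deg G_B\le2N+1$, the bet $B$ is supported in $\{-2N,\dots,1\}$. Both bets win 1 with probability $1/2$. The mean of a bet is $1-G'(1)$. This equals $1/4$ for $A$, and $(1-a(1))/4\ge1/4$ for $B$.

### 5.3 The value

Define the power series
$$V=\frac{g}{2g(1)\,R_A}=\frac1{1-z}\cdot\frac{g}{2g(1)\,P}.$$
As $\|1-P\|<1$, the series $g/(2g(1)P)$ is absolutely summable, and its sum is 1. Hence $V$ is bounded and $V_n\to1$. Recall that $V_n=0$ for $n<0$.

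For a credit $n\ge0$ and a bet $c\in\{A,B\}$ with outcome $X_c$, we have $\mathbb E\,V_{n+X_c}=(G_cV)_{n+1}$. So
$$\mathbb E\,V_{n+X_c}-V_n=\tfrac12(R_cV)_{n+1}=\frac1{4g(1)}\times\begin{cases}g_{n+1}&\text{if } c=A,\\ g_{n+1}-(ag)_{n+1}&\text{if } c=B.\end{cases} \tag{9}$$
By (8), both expressions are nonpositive and at least one is zero. Call a bet *tight at $n$* if its expression is zero.

Fix any strategy, and extend it past ruin by playing $A$. The increments of the credit are bounded and have conditional mean at least $1/4$. By the strong law for bounded martingale differences, the credit tends to $+\infty$ almost surely.

Now evaluate $V$ along the credit process stopped at ruin. By (9) this is a bounded supermartingale. By the previous paragraph it converges almost surely to the indicator of never being ruined. So the strategy survives with probability at most $V_0$. Equality holds exactly when the strategy almost surely plays only tight bets before ruin. Such a strategy exists, and therefore
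$$\mathrm{val}(A,B)=V_0=\frac1{2\big(1-\gamma(J+k(1))\big)}.$$
This value is rational and attained.

Take the computable threshold
$$p=\frac1{2\big(1-\gamma(J+\theta)\big)}\in(1/2,1).$$
Then $\operatorname{sign}(\mathrm{val}(A,B)-p)=\operatorname{sign}(k(1)-\theta)=\sigma\chi$, which is (1). This proves the hardness claims in part 1. The matching upper bounds hold because the value can be approximated to any given precision [6].

### 5.4 Optimal strategies

Under every strategy, each credit $n\ge0$ is reached before ruin with probability at least $2^{-n}$. So a strategy that depends only on the credit is optimal if and only if it plays a tight bet at every $n$.

If $\chi=1$, then $g$ has finite support. Thus $A$ is tight at all large $n$, and an eventually constant optimal strategy exists.

Suppose $\chi=0$. By (8) and (9), only $B$ is tight at $n$ when $(ag)_{n+1}<0$, and only $A$ is tight when $(ag)_{n+1}>0$. By Lemma 7, along some arithmetic progression an optimal strategy must play $B$ infinitely often, and must play $A$ on arbitrarily long stretches. No ultimately periodic strategy does this. This proves part 2 and completes the proof of Theorem 1. ∎

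## 6. Other objectives: proof of Theorem 2

### 6.1 A family of MDPs

Let $I=J+2$ and $D=(z+\dots+z^I)/(2I)$.

**Lemma 8.** Let $\ell=\sum_{j=1}^J\ell_jz^j$ have nonpositive tail sums and $\|\ell\|\le1/(8I)$. Let $\nu=\sum_{j=1}^I\nu_jz^j$ satisfy $\nu(1)=0$ and $\|\nu\|\le1/(4I)$. Then the polynomials
$$C_A=F_A=D,\qquad C_B=D+\ell(1-D),\qquad F_B=D(1-\ell)+\nu$$
have nonnegative coefficients and no constant term. Moreover, $C_c(1)+F_c(1)=1$ and $C_c(1)\le1/2$ for $c\in\{A,B\}$.

*Proof.* In degrees $1,\dots,I$, each coefficient is at least $1/(2I)-\|\ell\|-\|\nu\|\ge0$. In degree $n>I$, both $C_B$ and $F_B$ have coefficient $-\frac1{2I}\sum_{j\ge n-I}\ell_j\ge0$. Finally, $C_B(1)=(1+\ell(1))/2$ and $F_B(1)=(1-\ell(1))/2$, where $\ell(1)\le0$. ∎

Apply Proposition 6 with $\varepsilon=2^{-J}/(8I)$. For this section, replace $\ell,f,k$ by $\ell(2z),f(2z),k(2z)$. Equation (5) and the inequality $\ell_J+\sum\ell_j^+\le0$ are preserved. We now have $\|\ell\|\le1/(8I)$ and
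$$\operatorname{sign}\big(k(1/2)-\theta\big)=\sigma\chi.$$
By (5), $\|k\|\le\|f\|/(1-\|\ell\|)<\infty$.

Given $\nu$ as in Lemma 8, define an MDP $\mathcal M_\nu$ with two phases. The initial pumping phase follows [15].

1. Starting from weight 0, it uses a fair coin to accumulate a weight $\Gamma$ in unit steps, with $\Pr(\Gamma=n)=2^{-n-1}$ for $n\ge0$. It then enters the decision state.
2. In the decision state, the controller picks $c\in\{A,B\}$. With probability $(C_c)_j$, the weight drops by $j$ and play returns to the decision state. With probability $(F_c)_j$, the weight drops by $j$ and play stops.

Let $Z$ be the final weight.

**Lemma 9.** Let $\varphi:\mathbb Z\to\mathbb Z$ be one of $\pm[x\ge0]$, $\pm x^+$, $\pm x^-$. One can compute $\nu$ and a rational $p$ such that, in $\mathcal M_\nu$, the supremum of $\mathbb E\varphi(Z)$ over strategies is attained and
$$\operatorname{sign}\big(\max\mathbb E\varphi(Z)-p\big)=\sigma\chi .$$

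*Proof.* Polynomials, and series with exponentially decaying coefficients such as $1/(1-D)$, act by convolution on functions $\mathbb Z\to\mathbb R$ of at most linear growth.

Applying $1-z$ to $[x\ge0]$ gives the unit mass at 0. Applying $(1-z)^2$ to $x^+$ or $x^-$ gives the unit mass at 1. Take $\nu=\pm\kappa z^2(1-z)f$ in the first case, and $\nu=\pm\kappa z(1-z)^2f$ in the other two. The sign is the one in $\varphi$, and $\kappa>0$ is a rational small enough for Lemma 8. In every case,
$$\nu\varphi=\kappa z^2f.$$

Define
$$W=\frac{D}{1-D}\,\varphi+\frac{\kappa z^2k}{1-D}.$$
Since $1-C_B=(1-\ell)(1-D)$, we get
$$F_A\varphi+C_AW-W=-\kappa z^2k,\qquad F_B\varphi+C_BW-W=\kappa z^2(f+\ell k-k).$$
By (5), the pointwise maximum of these two functions is zero. So $W$ satisfies the Bellman equation at the decision state.

The function $W$ grows at most linearly, weight changes are bounded, and each decision stops the play with probability at least $1/2$. The remainder after iterating the Bellman equation $t$ times therefore tends to zero under every strategy. Hence $W$ is the optimal value function, and choosing a maximizing action at every weight is optimal.

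Let $Y$ be independent of $\Gamma$, with probability generating function $D/(1-D)$. Averaging $W$ over $\Gamma$ gives
$$\max\mathbb E\varphi(Z)=\mathbb E\varphi(\Gamma-Y)+\frac{\kappa\,k(1/2)}{8\,(1-D(1/2))}. \tag{10}$$
The first term is a computable rational, because
$$\Pr(\Gamma\ge Y)=\mathbb E(\Gamma-Y)^+=\mathbb E\,2^{-Y},\qquad \mathbb E(\Gamma-Y)^-=\mathbb E\,2^{-Y}-1+\mathbb EY.$$
Let $p$ be the right side of (10) with $\theta$ in place of $k(1/2)$. ∎

### 6.2 The five objectives

Both signs of $\sigma$ and of $\varphi$ are available. So Lemma 9 handles maxima and minima, with strict or non-strict comparison.

**Items 1 and 2.** The weight first rises and then falls, so it stays nonnegative exactly when $Z\ge0$. Use $\varphi=\pm[x\ge0]$. For item 1, subdivide each drop into unit steps and let the stopped state loop with weight 0.

**Item 3.** As in [15], one step consists of choosing an action and making its random transition. Implement the first phase in $\Gamma+1$ steps. Implement a drop by $j\ge1$ in $j$ steps of weight $-1$. After stopping, follow the weights $-1,0,-1,0,\dots$. The weight first becomes negative after exactly $2(\Gamma+1)+Z^+$ steps. The expected termination time is $4+\mathbb EZ^+$, so use $\varphi=\pm x^+$.

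**Item 4.** The partial expectation is the expectation of the accumulated weight multiplied by the indicator of reaching the goal. After stopping, let the controller choose between the goal and a failure state. The maximal partial expectation is then $\max\mathbb EZ^+$, so use $\varphi=x^+$, with threshold $p$.

The conditional expectation is the expected accumulated weight given that the goal is reached. Add an initial fair coin. On heads, run the MDP just described. On tails, go to the goal with a random integer weight of mean $-p$.

Suppose a strategy has partial expectation $E$ and goal probability $q$ in the first branch. Its overall conditional expectation is $(E-p)/(1+q)$. The supremum of this expression has the same sign as $\max E-p$, so compare it with 0.

**Item 5.** The conditional value-at-risk at level $1/2$ is the mean of the lowest half of the distribution of outcomes. With probability $2/3$, stop at once with weight 0; otherwise run $\mathcal M_\nu$. Under every strategy, the lowest half consists of all the negative outcomes together with some zeros. Its mean is $-\frac23\mathbb EZ^-$, so use $\varphi=-x^-$. ∎

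## 7. Linear-constraint loops: proof of Theorem 3

Apply Proposition 6 with $\sigma=+1$ and $\varepsilon=1/(8I)$, this time without rescaling. Let $\alpha=C_A$ and $\beta=C_B$ be the nonnegative polynomials of Lemma 8. Their degrees are at most $r=I+J$.

Put $h=k/(1-D)\ge0$. Then
$$h-\alpha h=k,\qquad h-\beta h=k-\ell k,\qquad \sum_nh_n=2k(1).$$
For $n\ge J$ we have $f_n=0$, so (5) gives
$$h_n=\max\{(\alpha h)_n,(\beta h)_n\}.$$

Consider the following loop in the variables $x_1,\dots,x_r,s$, where primes denote new values:
$$s\ge0,\qquad x_1'\ge\sum_j\alpha_jx_j,\qquad x_1'\ge\sum_j\beta_jx_j,\qquad x'_{j+1}=x_j\ \ (j<r),\qquad s'=s-x_1'.$$
Start it at the computable rational state $x_j=h_{J-j}$, $\ s=2\theta-\sum_{n<J}h_n$.

Since $\alpha,\beta\ge0$, induction shows that the successive values of $x_1'$ in any run are at least $h_J,h_{J+1},\dots$. An infinite run therefore forces $\sum h_n\le2\theta$. Conversely, if $\sum h_n\le2\theta$, then always choosing the least allowed $x_1'$ gives an infinite rational run. So over ℝ or ℚ, an infinite run exists exactly when $k(1)\le\theta$, that is, when the machine does not halt.

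For ℤ, let $\Lambda$ be a common denominator of the coefficients of $\alpha$ and $\beta$. Replace each primed variable $v'$ by $v'/\Lambda$, and scale the initial state by a positive integer to make it integral. The constraints are homogeneous. Runs of the new loop are therefore runs of the old loop with the $t$-th state multiplied by a fixed constant times $\Lambda^t$. The least run is now integral, so the same equivalence holds over ℤ. ∎

## 8. Remarks

The constant $N$ is effective but large. We do not know the smallest range of payoffs for which solvency games are undecidable. Our proofs use the maximum in (5) essentially, so they do not decide the status of the Positivity problem. They also leave open the value-1 problem for termination in selected states [5, 15].

## References

1. N. Balaji, S. Kiefer, P. Novotný, G. A. Pérez, M. Shirmohammadi. On the complexity of value iteration. ICALP 2019.
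2. A. M. Ben-Amram, S. Genaim, A. N. Masud. On the termination of integer loops. ACM TOPLAS 34(4), 2012.
3. A. M. Ben-Amram, S. Genaim, J. Ouaknine, J. Worrell. Termination analysis of linear-constraint programs. arXiv:2509.06752.
4. N. Berger, N. Kapur, L. J. Schulman, V. V. Vazirani. Solvency games. FSTTCS 2008.
5. T. Brázdil, V. Brožek, K. Etessami, A. Kučera, D. Wojtczak. One-counter Markov decision processes. SODA 2010. arXiv:0904.2511.
6. T. Brázdil, V. Brožek, K. Etessami, A. Kučera. Approximating the termination value of one-counter MDPs and stochastic games. ICALP 2011. arXiv:1104.4978.
7. T. Brázdil, A. Kučera, P. Novotný, D. Wojtczak. Minimizing expected termination time in one-counter Markov decision processes. ICALP 2012. arXiv:1205.1473.
8. K. Chatterjee, L. Doyen. Energy and mean-payoff parity Markov decision processes. MFCS 2011.
9. M. Dantam, R. Mayr. Approximating the value of energy-parity objectives in simple stochastic games. MFCS 2023.
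10. K. Etessami, M. Yannakakis. Recursive Markov chains, stochastic grammars, and monotone systems of nonlinear equations. J. ACM 56(1), 2009.
11. Q. Guilmant, F. Luca, R. Mayr, J. Ouaknine, J. Worrell. On periodic and aperiodic optimal strategies in solvency games. arXiv:2609.19438.
12. T. Karimov, J. Ouaknine, J. Worrell. Termination is decidable for linear constraint loops over the reals. arXiv:2612.11770.
13. R. Mayr, S. Schewe, P. Totzke, D. Wojtczak. MDPs with energy-parity objectives. LICS 2017.
14. M. Minsky. *Computation: Finite and Infinite Machines.* Prentice-Hall, 1967.
15. J. Piribauer, C. Baier. Positivity-hardness results on Markov decision processes. TheoretiCS, 2024, Article 9. arXiv:2302.13675.
16. H. T. Siegelmann, E. D. Sontag. On the computational power of neural nets. J. Comput. Syst. Sci. 50(1), 1995.
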